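\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bb}[1]{\mathbf{#1}}
\newcommand{\brk}{\underline{\mathbf{rk}}}
\newcommand{\srk}{\mathrm{srk}}
\newcommand{\crk}{\mathrm{crk}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Pic}{\mathrm{Pic}}

\title{Border rank, smoothable rank and the size of wildness}
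\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A form or a tensor is wild if its smoothable rank exceeds its border rank. We bound how large this excess can be. For a cubic form in $m$ variables, the two ranks differ by at most $m$, and this is optimal up to $O(\sqrt m)$. In degree $d$, they differ by $O(m^{d-2})$, one order of magnitude below the generic rank. On any smooth projective toric variety, their ratio is bounded by a constant depending only on the degree and on the monoid of effective classes. The proofs collide a border rank decomposition into a single point. As a consequence, up to errors of the same size, border rank is determined by the smoothability of explicit algebras: the apolar algebra with square-zero variables adjoined.
\end{abstract}

{\footnotesize
\noindent\textbf{Keywords:} Border rank, Smoothable rank, Wild forms, Apolarity, Cox ring, Hilbert scheme of points.

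\noindent\textbf{AMS Mathematical Subject Classification 2020:} Primary 14N07; Secondary 14C05, 14M25, 15A69, 68Q17.
}

\tableofcontents

\section{Introduction}

Border rank is a basic measure of complexity for tensors and homogeneous polynomials. By a theorem of Bini \cite{Bin80}, it controls the exponent $\omega$ of matrix multiplication; see \cite[Chapter 15]{BCS97}. It is defined through limits of spans of points, and these limits are what makes it hard to handle.

One would like to pass to the limit first and take the span afterwards. This leads to the {\it smoothable rank} $\srk(F)$, the least length of a smoothable finite scheme whose span contains $F$. One always has $\brk(F)\leq \srk(F)$. Buczy\'nska and Buczy\'nski \cite{BB15} found a cubic in five variables with $\brk(F)=5$ and $\srk(F)=6$, and called {\it wild} the elements for which the inequality is strict. Wild elements of minimal border rank were later characterized by Huang, Micha{\l}ek and Ventura \cite{HMV} for forms, and by Jelisiejew, Landsberg and Pal \cite{JLP} for $3$-tensors.

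Because of wildness, border apolarity \cite{BB21} works with possibly nonsaturated ideals, lying in a component $\mathrm{Slip}_{r,X}$ of a multigraded Hilbert scheme. Ma\'ndziuk and Ventura \cite{MV} compared the resulting border varieties of sums of powers with loci in the usual Hilbert scheme, and showed how wildness obstructs this comparison. They also asked for criteria for membership in $\mathrm{Slip}_{r,X}$. If that condition is dropped, border apolarity is subject to the cactus barrier \cite{BB26,Buc26}, which for cubics and $3$-tensors is linear in the number of variables. See \cite{DM26,Man26} for recent methods that go beyond cactus varieties and weak border apolarity.

This raises a quantitative question: how much is lost by ignoring wildness and working with smoothable schemes alone? Upper bounds on $\srk(F)$ for a form of degree $d$ and border rank $r$ follow from upper bounds on its Waring rank. These are $4^r d$, by Dutta, Gesmundo, Ikenmeyer, Jindal and Lysikov \cite{DGIJL}, and $d\cdot r^{O(\sqrt r)}$, by Shpilka \cite{Shp}. For cubics, the elementary bound is quadratic in $r$. We show that the loss is far smaller.\\

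\noindent{\bf Main results.}\\
Let $g_j(n)$ be the generic Waring rank of forms of degree $j$ in $n$ variables. Thus $g_1(n)=1$, $g_2(n)=n$, and $g_j(n)=\Theta(n^{j-1})$ for fixed $j\geq 1$ \cite{AH}.

\begin{theo*}[Theorem \ref{thm:forms} and Proposition \ref{prop:sharp}]
Let $F$ be a form of degree $d\geq 2$ in $m\geq 2$ variables. Then
\[
\brk(F)\leq \srk(F)\leq \brk(F)+\sum_{j=1}^{d-1} g_j(m-1).
\]
In particular, every cubic satisfies $\srk(F)\leq \brk(F)+m$. For infinitely many $m$, there is a cubic with $\srk(F)\geq \brk(F)+m-3\sqrt{2m}-1$.
\end{theo*}

The error term does not depend on the border rank, which for cubics may be as large as $m^2/6$. Hence, along any sequence of cubics whose border rank is superlinear in $m$, the ratio $\srk/\brk$ tends to one (Corollary \ref{cor:cubics}). This is the range in which complexity theory needs lower bounds.

In the general toric setting of border apolarity, we obtain a multiplicative bound.

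\begin{theo*}[Theorem \ref{thm:toric}]
Let $X$ be a smooth projective toric variety, embedded by a very ample class $\bb v$. There is a constant $\kappa$, depending only on $\bb v$ and on the monoid of effective classes, such that $\srk(F)\leq \kappa\cdot \brk(F)$ for every $F$ of degree $\bb v$. For the Segre-Veronese embedding of degree $(d_1,\ldots,d_k)$ one may take $\kappa=\prod_i(d_i+1)$, whatever the dimensions of the factors.
\end{theo*}

Our construction also removes the search for an apolar ideal or scheme. Let $A_F$ be the apolar algebra of $F$, with maximal ideal $\mathfrak m$, and set
\[
A_F\langle N\rangle = A_F[z_1,\ldots,z_N]\big/\big(\mathfrak m z_i,\ z_iz_j \mid 1\leq i,j\leq N\big).
\]

\begin{theo*}[Theorem \ref{thm:algebra}]
Let $F$ be a concise cubic in $m$ variables and let $N\geq 0$. The algebra $A_F\langle N\rangle$ is smoothable if $N\geq \brk(F)-m$, and is not smoothable if $N<\brk(F)-2m-2$.
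\end{theo*}

There is a version for every toric variety. In particular, $\omega$ is the growth rate of a smoothability threshold (Corollary \ref{cor:omega}).

The arguments are elementary and build on several known ideas. Apolar schemes supported at one point were used by Bernardi and Ranestad \cite{BR13} to bound cactus rank; their schemes need not be smoothable. Lemma \ref{lem:limits} is an affine form of the fact that border and smoothable ranks agree in high degree \cite{BB14}. The link between border rank and smoothable algebras appears in work of Bl\"aser and Lysikov \cite{BL16}, and averaging over roots of unity is classical interpolation. The main step is Theorem \ref{thm:collision}. Shrinking a decomposition to the origin creates poles only in lower degrees, and we cancel them using a number of points that does not depend on the decomposition.

These results have two limitations. They reduce superlinear lower bounds on border rank to questions of smoothability, but they do not prove such a bound for any explicit tensor. Moreover, for nonsymmetric tensors we obtain a constant factor and not an additive error.\\

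\noindent{\bf Organisation of this paper.}\\
In \S\ref{sec:prelim}, we fix notation and describe smoothable schemes by limits of functionals. In \S\ref{sec:collision}, we introduce the smoothable hull length and prove the collision theorem. In \S\ref{sec:wild}, we derive the bounds on wildness and show that the one for cubics is asymptotically sharp. In \S\ref{sec:algebra}, we study the algebras $A_F\langle N\rangle$. Open questions are listed in \S\ref{sec:outlook}.

\section{Cox rings, ranks and functionals}\label{sec:prelim}

We work over $\CC$, and limits are taken in the Euclidean topology.

\subsection{Limits of evaluations}

A finite scheme is {\it smoothable} if it is a flat limit of reduced ones. We use two standard facts \cite[Theorem 1.1]{BJ17}. Smoothability does not depend on the choice of an embedding in a smooth variety, and a finite scheme is smoothable if and only if each of its connected components is. A finite algebra is called smoothable if its spectrum is.

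Let $P$ be a polynomial ring in $n$ variables, and let $P^\vee$ be the space of {\it all} linear functionals on $P$. We give $P^\vee$ the topology of pointwise convergence, which is metrizable because $P$ has a countable basis. For $p\in \CC^n$, let $\delta_p\in P^\vee$ be evaluation at $p$.

\begin{definition}
For $R\geq 0$, let $\Sigma_R(P)\subset P^\vee$ be the closure of the set of functionals $\sum_{i=1}^R c_i\delta_{p_i}$, where $c_i\in\CC$ and $p_i\in\CC^n$.
\end{definition}

\noindent Since addition is continuous, $\Sigma_R(P)+\Sigma_{R'}(P)\subseteq \Sigma_{R+R'}(P)$.

\begin{lemma}\label{lem:limits}
A functional $\lambda$ lies in $\Sigma_R(P)$ if and only if $\lambda(I_Z)=0$ for some smoothable scheme $Z\subset \Spec\, P$ of length at most $R$.
\end{lemma}
\begin{proof}
Suppose that $\lambda=\lim_k\lambda_k$, where $\lambda_k$ is a combination of the evaluations at a set $Z_k$ of $R$ distinct points. Embed $\Spec\, P$ in $\PP^n$ as the complement of the hyperplane $h=0$. As $\mathrm{Hilb}^R(\PP^n)$ is compact, we may assume that $Z_k$ converges to a scheme $\overline Z$. Its affine part $Z$ is a union of connected components of $\overline Z$, so it is smoothable.

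Let $0\neq f\in I_Z$, let $\tilde f$ be its homogenization, and put $e=R+\deg f$. The form $h^R$ vanishes on the components of $\overline Z$ at infinity, because they have length at most $R$. Hence $h^R\tilde f\in (I_{\overline Z})_e$. Every scheme of length $R$ imposes independent conditions on forms of degree $e\geq R$, so $(I_{Z_k})_e$ converges to $(I_{\overline Z})_e$ in the Grassmannian. Dehomogenizing, we find polynomials $f_k$ of degree at most $e$ that vanish on $Z_k$ and converge to $f$. Therefore $\lambda(f)=\lim_k\lambda_k(f_k)=0$.

Conversely, let $Z=\lim_k Z_k$ with $Z_k$ reduced, and suppose that $\lambda(I_Z)=0$. Choose monomials $b_1,\ldots,b_\ell$ forming a basis of $P/I_Z$. They form a basis of $P/I_{Z'}$ for every $Z'$ near $Z$ in the Hilbert scheme. For $f\in P$, write $f\equiv\sum_i a_i(f,Z')b_i$ modulo $I_{Z'}$; the coefficients are continuous in $Z'$. The functional $\lambda_k(f)=\sum_i a_i(f,Z_k)\lambda(b_i)$ vanishes on $I_{Z_k}$, so it is a combination of $\ell\leq R$ evaluations. Finally, $\lambda_k\to\lambda$.
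\end{proof}

\subsection{Toric apolarity and ranks}

Our notation follows \cite{BB21,MV}; for toric varieties, see \cite{CLS}. Let $X$ be a smooth projective toric variety. Its Cox ring $S$ is a polynomial ring in variables $y_i$, positively graded by $\Pic(X)\cong\ZZ^s$. A class $\bb u$ is {\it effective} if $S_{\bb u}\neq 0$. Let $T_{\bb u}=S_{\bb u}^*$. We regard $T_{\bb u}$ as a subspace of $S^\vee$, by extending a functional by zero in all other degrees.

\begin{definition}[{\bf Border rank}]
Let $\bb u$ be effective. The {\it border rank} $\brk(F)$ of $F\in T_{\bb u}$ is the least $r\geq 0$ such that $F$ is a limit, in $T_{\bb u}$, of functionals $\sum_{i=1}^r c_i\delta_{p_i}|_{S_{\bb u}}$. We write $g_{\bb u}$ for the largest border rank in $T_{\bb u}$.
\end{definition}

The number $g_{\bb u}$ is finite, because evaluations span $T_{\bb u}$. If $\bb v$ is very ample, the affine cone over $X\subset\PP(T_{\bb v})$ is the closure of the set of functionals $c\,\delta_p|_{S_{\bb v}}$, so we recover the usual border rank with respect to $X$. For $X=\PP^{m-1}$, differentiation identifies $T_d$ with the space of forms of degree $d$, and evaluations with powers of linear forms. In this case $g_d=g_d(m)$, with $g_0(m)=1$.

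\begin{definition}[{\bf Cactus rank, smoothable rank, wildness}]
Let $\bb v$ be very ample and $0\neq F\in T_{\bb v}$. A finite scheme $Z\subset X$ is {\it apolar} to $F$ if $F$ kills every section in $S_{\bb v}$ vanishing on $Z$. The {\it cactus rank} $\crk(F)$ is the least length of an apolar scheme. The {\it smoothable rank} $\srk(F)$ is the least length of a smoothable apolar scheme. The element $F$ is {\it wild} if $\srk(F)>\brk(F)$.
\end{definition}

Both $\crk(F)$ and $\brk(F)$ are at most $\srk(F)$ \cite{BB15}. The {\it apolar algebra} of $F$ is $A_F=S/\Ann(F)$, where $\Ann(F)=\{f\in S\mid F(fS)=0\}$. It is a finite graded local algebra. An ideal is contained in $\Ann(F)$ exactly when the functional $F$ kills it. A form is {\it concise} if $\Ann(F)$ contains no nonzero linear form.

\section{Colliding a border rank decomposition}\label{sec:collision}

\subsection{The smoothable hull length}

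Fix a very ample class $\bb v$ and $0\neq F\in T_{\bb v}$.

\begin{definition}[{\bf Smoothable hull length}]
We write $\sh(F)$ for the least length of a smoothable subscheme of $\Spec\, S$ containing $\Spec\, A_F$.
\end{definition}

\noindent By Lemma \ref{lem:limits},
\begin{equation}\label{eq:sh}
\sh(F)=\min\{R\mid F\in\Sigma_R(S)\}.
\end{equation}
Thus border rank asks for convergence to $F$ in degree $\bb v$ only, while $\sh(F)$ also asks for convergence to zero in every other degree.

\begin{proposition}\label{prop:hull}
We have $\brk(F)\leq\srk(F)\leq\sh(F)$.
\end{proposition}
\begin{proof}
Only the second inequality needs a proof. Let $\sigma$ be a maximal cone of the fan. The corresponding affine chart of $X$ is $\Spec\, P$, where $P=\CC[y_i\mid i\in\sigma]$. Sections are restricted to this chart by setting $y_i=1$ for $i\notin\sigma$. Since $X$ is smooth, the degrees of the variables $y_i$ with $i\notin\sigma$ form a basis of $\Pic(X)$.

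Write each monomial of $S_{\bb v}$ as $b'b''$, where $b''\in P$ and $b'$ involves only the variables outside $\sigma$. Let $G$ be the sum of the distinct monomials $b'$ that occur. They have distinct degrees, so the degree $\bb v$ part of $Gb''$ is exactly $b'b''$.

Consider the continuous map $\pi\colon S^\vee\to P^\vee$ given by $\pi(\lambda)(f)=\lambda(Gf)$. It sends each evaluation to a multiple of an evaluation, so it sends $\Sigma_R(S)$ into $\Sigma_R(P)$. Take $R=\sh(F)$. By Lemma \ref{lem:limits}, $\pi(F)$ kills the ideal of a smoothable scheme $Z\subset\Spec\, P\subset X$ of length at most $R$. By the choice of $G$, the value of $F$ on a section equals the value of $\pi(F)$ on its restriction to the chart. Hence $Z$ is apolar to $F$.
\end{proof}

\subsection{The collision theorem}

In this subsection, $S$ may be any polynomial ring positively graded by a lattice $M$. The spaces $T_{\bb u}$, border rank and the numbers $g_{\bb u}$ are defined as before.

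A {\it weight} is an injective homomorphism $w\colon M\to\RR$ that is positive on the degrees of the variables. Weights exist, because positivity defines a nonempty open cone and injectivity fails only on countably many hyperplanes. Given a weight $w$, a subgroup $\Lambda\subseteq M$ of finite index and an effective class $\bb v$, put
\[
L(\bb v)=\{\bb u\in\bb v+\Lambda \mid \bb u \text{ is effective and } w(\bb u)<w(\bb v)\}.
\]
This is a finite set.

\begin{theorem}\label{thm:collision}
Let $q=[M:\Lambda]$ and let $\lambda=\lambda_{\bb v}+\sum_{\bb u\in L(\bb v)}\lambda_{\bb u}$, where $\lambda_{\bb v}\in T_{\bb v}$ and $\lambda_{\bb u}\in T_{\bb u}$. Then $\lambda\in\Sigma_R(S)$ for
\[
R=q\Big(\brk(\lambda_{\bb v})+\sum_{\bb u\in L(\bb v)}g_{\bb u}\Big).
\]
\end{theorem}
\begin{proof}
We use induction on the cardinality of $L=L(\bb v)$. Put $r=\brk(\lambda_{\bb v})$ and $R'=q\sum_{\bb u\in L}g_{\bb u}$. We first note that
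\begin{equation}\label{eq:lower}
\bigoplus_{\bb u\in L}T_{\bb u}\subseteq\Sigma_{R'}(S).
\end{equation}
This is clear if $L$ is empty. Otherwise, let $\bb v'$ be the element of $L$ of largest weight. Then $L(\bb v')=L\setminus\{\bb v'\}$, and every element of $T_{\bb v'}$ has border rank at most $g_{\bb v'}$. So \eqref{eq:lower} follows from the induction hypothesis for $\bb v'$.

We must show that $\lambda\in\Sigma_{qr+R'}(S)$. This set is closed. Approximating $\lambda_{\bb v}$ and keeping the other components fixed, we may therefore assume that $\lambda_{\bb v}$ is the restriction to $S_{\bb v}$ of a functional $\mu=\sum_{i=1}^r c_i\delta_{p_i}$. Let $\mu_{\bb u}\in T_{\bb u}$ denote the restriction of $\mu$ to $S_{\bb u}$.

A homomorphism $\chi\colon M\to\CC^*$ acts on points by multiplying the coordinate $y_j$ by $\chi(\deg y_j)$. Then $\delta_{\chi\cdot p}=\chi(\bb u)\delta_p$ on $S_{\bb u}$. For real $t>0$, let $t^w$ be the homomorphism $\bb u\mapsto t^{w(\bb u)}$. Define
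\[
\mu^t=\frac{t^{-w(\bb v)}}{q}\sum_{i=1}^r\ \sum_{\chi\in\mathrm{Hom}(M/\Lambda,\,\CC^*)} c_i\,\chi(\bb v)^{-1}\,\delta_{(\chi t^w)\cdot p_i}\ \in\ \Sigma_{qr}(S).
\]
By orthogonality of characters,
\[
\mu^t|_{S_{\bb u}}=
\begin{cases}
t^{\,w(\bb u)-w(\bb v)}\mu_{\bb u} & \text{if } \bb u\in\bb v+\Lambda,\\
0 & \text{otherwise.}
\end{cases}
\]
So, as $t\to 0$, the functional $\mu^t$ can diverge only in the degrees belonging to $L$. We correct it there by
\[
\nu^t=\sum_{\bb u\in L}\big(\lambda_{\bb u}-t^{\,w(\bb u)-w(\bb v)}\mu_{\bb u}\big).
\]
For each fixed $t$, we have $\nu^t\in\Sigma_{R'}(S)$ by \eqref{eq:lower}. Hence $\mu^t+\nu^t\in\Sigma_{qr+R'}(S)$.

This sum agrees with $\lambda$ in degree $\bb v$, in the degrees of $L$, and in all degrees outside $\bb v+\Lambda$. Every remaining effective degree has weight greater than $w(\bb v)$, because $w$ is injective, and there the sum tends to zero. Therefore $\mu^t+\nu^t\to\lambda$ in $S^\vee$, and $\lambda\in\Sigma_{qr+R'}(S)$.
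\end{proof}

\begin{remark}
The order of the limits matters. The correcting points approach the origin first, then the points $p_i$ do, and the limit defining the border rank is taken last. This is why the order of approximation of the original decomposition plays no role.
\end{remark}

\begin{corollary}\label{cor:hullforms}
Let $F$ be a nonzero form of degree $d\geq 3$ in $m$ variables. Then
\[
\sh(F)\leq\brk(F)+\sum_{j=0}^{d-1}g_j(m)
\qquad\text{and}\qquad
\sh(F)\leq(d-1)\big(\brk(F)+1\big).
\]
In particular, $\sh(F)\leq\brk(F)+m+2$ if $d=3$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:collision} to $\lambda=F$ and use \eqref{eq:sh}. For the first bound take $\Lambda=\ZZ$, so that $L(d)=\{0,\ldots,d-1\}$. For the second take $\Lambda=(d-1)\ZZ$, so that $L(d)=\{1\}$.
\end{proof}

\section{Bounds on wildness}\label{sec:wild}

\subsection{Forms}

To bound smoothable rank, we may collide the points directly in an affine chart of projective space. This saves one variable and one point.

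\begin{theorem}\label{thm:forms}
Let $F$ be a nonzero form of degree $d\geq 2$ in $m\geq 2$ variables. Then
\[
\srk(F)\leq\brk(F)+\sum_{j=1}^{d-1}g_j(m-1).
\]
More precisely, $F$ has a smoothable apolar scheme of at most this length supported at a single point.
\end{theorem}
\begin{proof}
Let $r=\brk(F)$ and $S=\CC[y_0,\ldots,y_{m-1}]$. We begin with one step of border substitution \cite{BL16,LM17}. Write $F=\lim_k F_k$, where $F_k=\sum_{i=1}^r c_{k,i}\delta_{p_{k,i}}|_{S_d}$. After rescaling and passing to a subsequence, the vectors $p_{k,1}$ converge to a nonzero vector. Choose coordinates in which this vector is $e=(1,0,\ldots,0)$. Applying to $F_k$ linear transformations that tend to the identity, we may assume that $p_{k,1}=e$ for all $k$. Let $P=\CC[y_1,\ldots,y_{m-1}]$. Since $\delta_e$ vanishes on $P_d$, the restriction $F|_{P_d}$ has border rank at most $r-1$.

Define $\lambda\in P^\vee$ by $\lambda(f)=F(y_0^{d-j}f)$ for $f\in P_j$ with $j\leq d$, and by $\lambda(P_j)=0$ for $j>d$. Its component of degree $d$ is $F|_{P_d}$. Theorem \ref{thm:collision}, applied to $P$ with $\Lambda=M=\ZZ$, gives $\lambda\in\Sigma_R(P)$ for
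\[
R=r-1+\sum_{j=0}^{d-1}g_j(m-1)=r+\sum_{j=1}^{d-1}g_j(m-1).
\]
By Lemma \ref{lem:limits}, $\lambda$ kills the ideal of a smoothable scheme $Z\subset\Spec\, P$ of length at most $R$. As $\lambda$ also kills all high powers of the ideal of the origin, we may replace $Z$ by its connected component at the origin.

View $\Spec\, P$ as the chart $y_0=1$ of $\PP^{m-1}$. For $f\in S_d$ we have $F(f)=\lambda(f(1,y_1,\ldots,y_{m-1}))$. Hence $Z$ is apolar to $F$.
\end{proof}

\begin{corollary}\label{cor:cubics}
The following statements hold:
\begin{enumerate}
\item[(i)] A nonzero cubic $F$ in $m$ variables satisfies $\srk(F)\leq\brk(F)+m$ and $\srk(F)\leq 2\,\brk(F)$.
\item[(ii)] Let $F_m$ be a sequence of cubics in $m$ variables. Then $\brk(F_m)/m\to\infty$ if and only if $\srk(F_m)/m\to\infty$. In this case $\srk(F_m)/\brk(F_m)\to 1$.
\end{enumerate}
\end{corollary}
\begin{proof}
The first inequality is trivial for $m=1$. Otherwise it is Theorem \ref{thm:forms}, since $g_1(m-1)+g_2(m-1)=m$. For the second, write $F$ in its essential variables, of which there are at most $\brk(F)$. Statement (ii) follows from (i).
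\end{proof}

\subsection{Sharpness for cubics}

Huang, Micha{\l}ek and Ventura \cite{HMV} linked wildness to the vanishing of the Hessian. We use the following quantitative form of their idea.

\begin{lemma}\label{lem:hessian}
Let $F$ be a concise cubic in $m$ variables whose Hessian matrix has rank at most $\rho$ at every point. Then $\crk(F)\geq 2m-\rho$.
\end{lemma}
\begin{proof}
Let $Z=\Spec\, B$ be apolar to $F$, and let $y\in S_1$ vanish at no point of $Z$. There is a functional $\lambda$ on $B$ such that $F(f)=\lambda(f/y^3)$ for all $f\in S_3$. Let $\overline B$ be the quotient of $B$ by the radical of the bilinear form $(a,b)\mapsto\lambda(ab)$.

The map $S_1\to\overline B$ given by $\ell\mapsto\ell/y$ is injective, because any $\ell$ in its kernel satisfies $F(\ell S_2)=0$. On its image $V$, the bilinear form is $(\ell,\ell')\mapsto F(y\ell\ell')$. This is the Hessian at the point $y$, so $\dim(V\cap V^\perp)\geq m-\rho$. Since the form on $\overline B$ is nondegenerate, $\dim V^\perp=\dim\overline B-m$. Therefore $\dim B\geq\dim\overline B\geq 2m-\rho$.
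\end{proof}

Like the example in \cite{BB15}, the next cubics are sums of tangent vectors at linearly dependent points.

\begin{proposition}\label{prop:sharp}
Let $k\geq 3$ and $m=\binom k2+k$. The cubic in $m$ variables
\[
F=\sum_{1\leq i<j\leq k}u_{ij}(x_i+x_j)^2
\]
satisfies $\brk(F)\leq m+k+1$ and $\crk(F)\geq 2m-2k$. Hence
\[
\srk(F)-\brk(F)\geq m-3\sqrt{2m}-1.
\]
\end{proposition}
\begin{proof}
Put $s_e=\sum_i x_i^e$. Expanding the cubes gives
\[
\sum_{i<j}(x_i+x_j)^3=(k-4)s_3+3s_1s_2,
\qquad
\sum_i(s_1+x_i)^3=(k+3)s_1^3+3s_1s_2+s_3.
\]
So $\sum_{i<j}(x_i+x_j)^3$ equals
\[
H=(k-5)s_3+\sum_i(s_1+x_i)^3-(k+3)s_1^3,
\]
which is a combination of $2k+1$ cubes. Since
\[
F=\lim_{t\to 0}\frac1{3t}\Big(\sum_{i<j}(x_i+x_j+tu_{ij})^3-H\Big),
\]
we obtain $\brk(F)\leq\binom k2+2k+1=m+k+1$.

The derivatives $\partial F/\partial u_{ij}=(x_i+x_j)^2$ are linearly independent and do not involve the variables $u_{ij}$. Moreover,
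\[
\sum_i c_i\frac{\partial F}{\partial x_i}=2\sum_{i<j}(c_i+c_j)u_{ij}(x_i+x_j),
\]
and for $k\geq 3$ this vanishes only when all $c_i$ are zero. Thus $F$ is concise. The block of the Hessian indexed by the $u_{ij}$ is zero, so the Hessian has rank at most $2k$. Lemma \ref{lem:hessian} gives $\crk(F)\geq 2m-2k$. The last inequality follows from $\srk(F)\geq\crk(F)$ and $k\leq\sqrt{2m}$.
\end{proof}

\subsection{Toric varieties and tensors}

\begin{theorem}\label{thm:toric}
Let $X$ be a smooth projective toric variety and let $\bb v$ be very ample. There is a constant $\kappa$, depending only on $\bb v$ and on the monoid of effective classes in $\Pic(X)$, such that
\[
\brk(F)\leq\srk(F)\leq\sh(F)\leq\kappa\cdot\brk(F)
\]
for every $0\neq F\in T_{\bb v}$. Furthermore:
\begin{enumerate}
\item[(i)] If $X$ is a product of $k$ projective spaces and $\bb v=(d_1,\ldots,d_k)$, one may take $\kappa=\prod_i(d_i+1)$.
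\item[(ii)] If $0\neq F\in\CC^a\otimes\CC^b\otimes\CC^c$, then $\sh(F)\leq 4\,\brk(F)+a+b+c+2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix a weight $w$. Only finitely many effective classes $\bb u$ satisfy $w(\bb u)<w(\bb v)$. Choose a subgroup $\Lambda\subseteq\Pic(X)$ of finite index containing none of the corresponding differences $\bb v-\bb u$. Then $L(\bb v)$ is empty. Theorem \ref{thm:collision} and Proposition \ref{prop:hull} give the inequalities with $\kappa=[\Pic(X):\Lambda]$. These choices involve only $\bb v$ and the effective monoid.

(i) Take $\Lambda=\bigoplus_i(d_i+1)\ZZ$. Every effective class in $\bb v+\Lambda$ is at least $\bb v$ in each coordinate, so $L(\bb v)$ is empty.

(ii) Grade $S$ by total degree. The functional $F\in S^\vee$ is then a cubic form in $a+b+c$ variables, and by \eqref{eq:sh} the number $\sh(F)$ is unchanged. For a point $(p,p',p'')\in\CC^a\oplus\CC^b\oplus\CC^c$, consider
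\[
\frac14\sum_{\varepsilon,\eta\in\{\pm1\}}\varepsilon\eta\,\delta_{(p,\,\varepsilon p',\,\eta p'')}.
\]
This functional agrees with $\delta_{(p,p',p'')}$ on $S_{(1,1,1)}$ and vanishes on all other monomials of total degree three. So the border rank of $F$ as a cubic form is at most four times its border rank as a tensor. Now apply Corollary \ref{cor:hullforms}.
\end{proof}

\section{Border rank and explicit algebras}\label{sec:algebra}

The definition of $\sh(F)$ ranges over all smoothable schemes containing $\Spec\, A_F$. We show that it is enough to test one algebra of each length. Recall that $A_F\langle N\rangle$ is obtained from $A_F$ by adjoining $N$ variables annihilated by the whole maximal ideal. Its dimension is $\dim A_F+N$.

\begin{proposition}\label{prop:padding}
Let $0\neq F\in T_{\bb v}$ and $N\geq 0$. Then $A_F\langle N\rangle$ is smoothable if and only if $\dim A_F+N\geq\sh(F)$.
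\end{proposition}
\begin{proof}
Put $R=\dim A_F+N$. Suppose that $A_F\langle N\rangle$ is smoothable. Extend $F$ to $S'=S[z_1,\ldots,z_N]$ by letting it vanish on the ideal $(z_1,\ldots,z_N)$. The extension factors through $A_F\langle N\rangle$, so it lies in $\Sigma_R(S')$ by Lemma \ref{lem:limits}. Restricting to $S$, we get $F\in\Sigma_R(S)$, that is, $\sh(F)\leq R$.

Conversely, suppose that $\sh(F)\leq R$. Adding reduced points if necessary, we find a smoothable algebra $B$ of dimension $R$ with a surjection $B\to A_F$. Its kernel $K$ has a basis $k_1,\ldots,k_N$. Choose a homomorphism $\Pic(X)\to\ZZ$ that is positive on the degrees of the variables, and use it to grade $A_F$. Let $a_i$ be a homogeneous basis of $\mathfrak m$, with degrees $w_i\geq 1$, and lift each $a_i$ to $b_i\in B$. Then
\[
b_ib_j=\sum_l c_{ij}^{\,l}\,b_l+k_{ij},\qquad k_{ij}\in K,
\]
where the $c_{ij}^{\,l}$ are the structure constants of $A_F$. They vanish unless $w_l=w_i+w_j$.

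For $t\neq 0$, use the basis of $B$ consisting of $1$, the elements $t^{w_i}b_i$ and the elements $tk_j$. The products are
\begin{align*}
(t^{w_i}b_i)(t^{w_j}b_j)&=\sum_l c_{ij}^{\,l}\,(t^{w_l}b_l)+t^{\,w_i+w_j-1}(t\,k_{ij}),\\
(t^{w_i}b_i)(tk_j)&=t^{w_i}(t\,b_ik_j),\\
(tk_i)(tk_j)&=t\,(t\,k_ik_j).
\end{align*}
Here $b_ik_j$ and $k_ik_j$ lie in the ideal $K$. So the structure constants are polynomials in $t$, and at $t=0$ they are those of $A_F\langle N\rangle$. This exhibits $A_F\langle N\rangle$ as a flat limit of copies of $B$. Hence it is smoothable.
\end{proof}

\begin{theorem}\label{thm:algebra}
Let $0\neq F\in T_{\bb v}$ and let $\kappa$ be as in Theorem \ref{thm:toric}. The least dimension of a smoothable algebra among the $A_F\langle N\rangle$ lies between $\brk(F)$ and $\kappa\cdot\brk(F)$. If $F$ is a concise cubic in $m$ variables, then:
\begin{enumerate}
\item[(i)] $A_F\langle N\rangle$ is smoothable for $N\geq\brk(F)-m$;
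\item[(ii)] $A_F\langle N\rangle$ is not smoothable for $0\leq N<\brk(F)-2m-2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Since $\sh(F)\geq\dim A_F$, Proposition \ref{prop:padding} shows that the least dimension in question is $\sh(F)$. The first statement is then Theorem \ref{thm:toric}. For a concise cubic, $A_F$ has Hilbert function $(1,m,m,1)$ and dimension $2m+2$. Statements (i) and (ii) follow from $\brk(F)\leq\sh(F)\leq\brk(F)+m+2$.
\end{proof}

\begin{example}
If $F$ is a concise cubic of minimal border rank, wild or not, then $A_F$ is smoothable. At the other extreme, a general cubic has border rank $m^2/6+O(m)$ \cite{AH}. The least number of square-zero variables that makes its apolar algebra smoothable is therefore also $m^2/6+O(m)$, although the algebra itself has dimension $2m+2$.
\end{example}

\begin{corollary}\label{cor:omega}
Let $M_n$ be the $n\times n$ matrix multiplication tensor, and let $N_n$ be the least $N$ such that $A_{M_n}\langle N\rangle$ is smoothable. Then
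\[
\omega=\lim_{n\to\infty}\frac{\log(n^2+N_n)}{\log n}.
\]
\end{corollary}
\begin{proof}
With respect to total degree, $A_{M_n}$ has Hilbert function $(1,3n^2,3n^2,1)$. Proposition \ref{prop:padding} and Theorem \ref{thm:toric}(ii) give
\[
\brk(M_n)\leq 6n^2+2+N_n\leq 4\,\brk(M_n)+3n^2+2.
\]
Since $\brk(M_n)=n^{\omega+o(1)}$ and $\omega\geq 2$ \cite[Chapter 15]{BCS97}, the claim follows.
\end{proof}

\section{Outlook and open problems}\label{sec:outlook}

Our bounds leave three questions open.

\begin{question}
Does every $F\in\CC^m\otimes\CC^m\otimes\CC^m$ satisfy $\srk(F)\leq\brk(F)+O(m)$? The proof for cubics does not carry over. For every weight, one of the degrees $(2,0,1)$ and $(0,2,1)$ precedes $(1,1,1)$, and border ranks in these degrees can be quadratic in $m$.
\end{question}

\begin{question}
For fixed $d\geq 4$, what is the order of growth of the largest value of $\srk(F)-\brk(F)$ among forms of degree $d$ in $m$ variables? Theorem \ref{thm:forms} gives $O(m^{d-2})$, and we have shown this to be sharp only for $d=3$.
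\end{question}

\begin{question}
For tensors of order $k$, Theorem \ref{thm:toric} gives $\srk(F)\leq 2^k\,\brk(F)$. Is $\srk(F)$ bounded by a polynomial in $k$ and $\brk(F)$?
\end{question}

\begin{small}
\begin{thebibliography}{99}

\bibitem{AH} J.~Alexander and A.~Hirschowitz, \emph{Polynomial interpolation in several variables}, J. Algebraic Geom. \textbf{4} (1995).

\bibitem{BR13} A.~Bernardi and K.~Ranestad, \emph{On the cactus rank of cubic forms}, J. Symbolic Comput. \textbf{50} (2013).

\bibitem{Bin80} D.~Bini, \emph{Relations between exact and approximate bilinear algorithms. Applications}, Calcolo \textbf{17} (1980).

\bibitem{BL16} M.~Bl\"aser and V.~Lysikov, \emph{On degeneration of tensors and algebras}, Proceedings of MFCS 2016.

\bibitem{BB14} W.~Buczy\'nska and J.~Buczy\'nski, \emph{Secant varieties to high degree Veronese reembeddings, catalecticant matrices and smoothable Gorenstein schemes}, J. Algebraic Geom. \textbf{23} (2014).

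\bibitem{BB15} W.~Buczy\'nska and J.~Buczy\'nski, \emph{On differences between the border rank and the smoothable rank of a polynomial}, Glasg. Math. J. \textbf{57} (2015).

\bibitem{BB21} W.~Buczy\'nska and J.~Buczy\'nski, \emph{Apolarity, border rank, and multigraded Hilbert scheme}, Duke Math. J. \textbf{170} (2021).

\bibitem{BB26} W.~Buczy\'nska and J.~Buczy\'nski, \emph{Apolarity for border cactus decompositions}, arXiv:2601.19558.

\bibitem{Buc26} J.~Buczy\'nski, \emph{Cactus barriers}, arXiv:2602.11309.

\bibitem{BJ17} J.~Buczy\'nski and J.~Jelisiejew, \emph{Finite schemes and secant varieties over arbitrary characteristic}, Differential Geom. Appl. \textbf{55} (2017).

\bibitem{BCS97} P.~B\"urgisser, M.~Clausen, and M.~A. Shokrollahi, \emph{Algebraic complexity theory}, Springer, 1997.

\bibitem{CLS} D.~Cox, J.~Little, and H.~Schenck, \emph{Toric varieties}, American Mathematical Society, 2011.

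\bibitem{DM26} M.~Dole\v{z}\'alek and M.~Micha{\l}ek, \emph{Nonlinear methods for tensors: determinantal equations for secant varieties beyond cactus}, arXiv:2602.12762.

\bibitem{DGIJL} P.~Dutta, F.~Gesmundo, C.~Ikenmeyer, G.~Jindal, and V.~Lysikov, \emph{Fixed-parameter debordering of Waring rank}, Proceedings of STACS 2024.

\bibitem{HMV} H.~Huang, M.~Micha{\l}ek, and E.~Ventura, \emph{Vanishing Hessian, wild forms and their border VSP}, Math. Ann. \textbf{378} (2020).

\bibitem{JLP} J.~Jelisiejew, J.~M. Landsberg, and A.~Pal, \emph{Concise tensors of minimal border rank}, Math. Ann. \textbf{388} (2024).

\bibitem{LM17} J.~M. Landsberg and M.~Micha{\l}ek, \emph{On the geometry of border rank decompositions for matrix multiplication and other tensors with symmetry}, SIAM J. Appl. Algebra Geom. \textbf{1} (2017).

\bibitem{Man26} T.~Ma\'ndziuk, \emph{Border rank lower bounds beyond weak border apolarity}, arXiv:2609.12121.

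\bibitem{MV} T.~Ma\'ndziuk and E.~Ventura, \emph{Border apolarity and varieties of sums of powers}, arXiv preprint, October 2023.

\bibitem{Shp} A.~Shpilka, \emph{Improved debordering of Waring rank}, arXiv preprint, 2025.

\end{thebibliography}
\end{small}

\end{document}
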